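\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\on}{\operatorname}
\newcommand{\mf}{\mathfrak}
\newcommand{\ol}{\overline}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\id}{\on{id}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\ad}{\on{ad}}
\newcommand{\SU}{\on{SU}}
\newcommand{\SL}{\on{SL}}
\newcommand{\Waff}{W^{\on{a}}}

\begin{document}
\title{Tilings and commutators in semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Meinrenken's tiling by the images $(\id-w)(A)$ of an alcove writes each
element of a maximal torus as a commutator with a unique Weyl group
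element. We extend it to a tiling of the whole compact group, indexed by
the flag manifold. We then determine the connected semisimple Lie groups
in which every element is a commutator: the only obstruction lies in the
center. In particular, the analogues of the conjectures of Ore and
Thompson hold for all connected simple Lie groups with trivial center.
For real simple Lie algebras, the bracket is surjective if and only if
the algebra is not Hermitian of non-tube type.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact, simply connected Lie group, $T$ a maximal torus
with Lie algebra $\mf{t}$, and $W$ the Weyl group. Fix an open alcove
$A\subset\mf{t}$ for the affine Weyl group $\Waff$. Building on
Waldspurger's decomposition of the positive root cone \cite{Wal},
Meinrenken \cite{Mei} found a tiling by images of the alcove.

\begin{theorem}[Meinrenken]\label{th:mei}
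The space $\mf{t}$ is the disjoint union of the sets $(\id-w)(A)$,
$w\in\Waff$.
\end{theorem}

This can be read as a statement about commutators
$[a,b]=aba^{-1}b^{-1}$. If $k\in N_G(T)$ represents $w\in W$, then
$\exp(x-wx)=[\exp x,k]$. So every element of $T$ is the commutator of a
point of $\exp A$ with a uniquely determined Weyl group element. This
refines Got\^o's theorem \cite{Got} that every element of a compact
connected semisimple group is a commutator.

Two questions arise: whether the tiling extends from $T$ to $G$, and
what becomes of Got\^o's theorem when $G$ is not compact. We answer both.
For the first, the Weyl group is replaced by the flag manifold.

\begin{theorem}\label{th:tiling}
Let $G$ be compact and simply connected. The sets
\[ V_k=\{[\exp x,k]\ |\ x\in A\},\qquad kT\in G/T,\]
are pairwise disjoint. Their union has full measure, and their closures
cover $G$. If $\Ad_g$ fixes no nonzero vector of $\mf{t}$, there is
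exactly one $x\in\ol{A}$ such that $g=[\exp x,k]$ for some $k\in G$.
\end{theorem}

The tiles that meet $T$ are the exponentials of those in Theorem
\ref{th:mei}. For $G=\SU(2)=S^3$, one tile is the identity element, and
the others are circles through the identity with that point removed.
For $\SU(n)$ we deduce that the commutator of two Haar random elements
has density at least $1/n$, and that this bound is sharp (Proposition
\ref{prop:density}).

Our main result concerns the second question. Let $G$ be any connected
semisimple real Lie group, not necessarily linear. Let
$\g=\mf{k}\oplus\mf{p}$ be a Cartan decomposition, and $K\subset G$ the
connected subgroup with Lie algebra $\mf{k}$.

\begin{theorem}\label{th:ore}
The following are equivalent:
\begin{enumerate}
\item[(i)] every element of $G$ is a commutator;
\item[(ii)] every central element of $G$ is a commutator;
\item[(iii)] the center of $G$ is contained in $[K,K]$.
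\end{enumerate}
If the center is trivial, there is moreover a conjugacy class
$\mathcal{C}$ with $G=\mathcal{C}\,\mathcal{C}$.
\end{theorem}

For example, (iii) holds whenever the symmetric space of $G$ has no
Hermitian factor. It holds for $\on{Sp}(2n,\R)$ exactly when $n$ is even.
The case of trivial center is the Lie group version of the conjectures
of Ore and J.~Thompson on finite simple groups; see \cite{EG,LOST}.
Besides the compact case, (i) was known for complex groups
(Pasiencier--Wang \cite{PaWa}) and for split groups modulo center
(Ellers--Gordeev \cite{EG}). The problem for general real forms was
taken up by \DJ okovi\'c \cite{Djo}, who settled several classical
families. Real hyperbolic isometries are treated in \cite{BM}, and
$\on{PU}(2,1)$ in \cite{PW}. To our knowledge the general case was open,
even for trivial center.

The delicate cases in the proof are the Hermitian Lie algebras of
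non-tube type,
\begin{equation}\label{eq:list}
\mf{su}(p,q)\ \ (p>q\ge1),\qquad \mf{so}^*(4m+2)\ \ (m\ge1),\qquad
\mf{e}_{6(-14)}.
\end{equation}
For these, and only these, the infinitesimal statement is false.

\begin{theorem}\label{th:bracket}
Let $\g$ be a real semisimple Lie algebra. Every element of $\g$ is a
bracket $[X,Y]$ if and only if no simple ideal of $\g$ belongs to the
list \eqref{eq:list}.
\end{theorem}

Akhiezer \cite{Akh} proved surjectivity of the bracket for most real
simple Lie algebras; those in \eqref{eq:list} are among the cases he
left open.

The proof of Theorem \ref{th:tiling} adapts the fixed point approach of
Bibikov and Zhgoon \cite{BZ} to Theorem \ref{th:mei}. Theorem
\ref{th:ore} is reduced to the compact case by a Gauss decomposition
with prescribed middle factor, an idea developed for Chevalley groups in
\cite{EG,CEG}. For real groups the middle factor cannot be prescribed
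freely. We prescribe it only modulo a compact subgroup, and show that
the remaining constraint can be met by multiplying with a central
element.

\section{Notation}\label{sec:notation}

We write $Z$ for the center of $G$, and $B$ for the Killing form.

If $G$ is compact and simply connected, we fix an invariant inner
product on $\g$, with associated distance $d$ on $G$. Each $g\in G$ is
conjugate to $\exp q(g)$ for a unique $q(g)\in\ol{A}$. For $x\in A$ the
centralizer of $\exp x$ is $T$. The set $q^{-1}(A)$ has full measure,
and $q$ is smooth on it.

For the rest of this section, $\g$ is simple and noncompact (possibly a
complex algebra regarded as real), and $G$ is \emph{simply connected}.
We refer to \cite[Ch.~VI, VII]{Kna} for the structure theory; statements
made there for finite center are pulled back from $G/Z$. The group $K$
is simply connected and contains $Z$, and $K/Z$ is compact. The
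subgroup $K'=[K,K]$ is compact, and either $K=K'$ or $K=K'\times\R$. In
the second case $\g$ is called \emph{Hermitian}. The torsion subgroup of
$Z$ is $Z_0=Z\cap K'$. Let $\Pi\subset Z$ be the kernel of the map from
$G$ to the simply connected group $G_\C$ with Lie algebra $\g\otimes\C$.

Let $\mf{a}\subset\mf{p}$ be maximal abelian, with centralizers $M$ in
$K$ and $L=M\exp\mf{a}$ in $G$. The connected subgroup $M'$ with Lie
algebra $[\mf{m},\mf{m}]$ is compact, semisimple and normal in $L$. In
the Hermitian case let $\vartheta\colon K\to\R$ be the projection, which
is defined up to scale. We use the same letter for the homomorphism
\[ \vartheta\colon L\to\R,\qquad m\exp y\mapsto\vartheta(m).\]
It is nonzero on $Z$, and $Z\cap\ker\vartheta=Z_0$.

Choose simple restricted roots $\alpha_1,\ldots,\alpha_r$, and let
$N,\ol{N}$ be the corresponding opposite unipotent subgroups. The root
spaces $\g^{\alpha_i},\g^{-\alpha_i}$ generate a simple subalgebra $\g_i$
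of real rank one, and the $\g_i$ generate $\g$. Let $G_i$ be the
connected subgroup with Lie algebra $\g_i$, and put $L_i=L\cap G_i$,
$\mf{a}_i=\mf{a}\cap\g_i$, and so on. Since $L$ normalizes $G_i$, the
group $L_i$ is normal in $L$. Fix a representative $s_i\in K\cap G_i$ of
the $i$-th simple reflection.

Call an index $i$ \emph{split} if
$\g_i\cong\mf{sl}(2,\R)\cong\mf{su}(1,1)\cong\mf{so}(2,1)$. Call it
\emph{linked} if it is split and $\langle\alpha_i,\alpha_j^\vee\rangle$
is odd for some split $j$. We need two facts from the classification;
see \cite[Ch.~X, Table VI]{Hel} for the restricted roots and \cite{Ada}
for $\Pi$.
\begin{enumerate}
\item[(C1)] If $\g$ is not Hermitian, then $|\Pi|\le2$, no $\g_i$ is
isomorphic to $\mf{su}(n,1)$ with $n\ge2$, and every split index is
linked.
\item[(C2)] If $\g$ is Hermitian, then $\Pi\cong\Z$ and the restricted
root system has type $C_r$ or $BC_r$. In the usual numbering, $\g_i$ is
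of the form $\mf{so}(m,1)$ for $i<r$, and every split index $i<r$ is
linked. One has $\g_r\cong\mf{su}(n,1)$, where $n\ge2$ for the algebras
\eqref{eq:list} and $n=1$ otherwise.
\end{enumerate}
The assertions about linked indices are checked as follows. In a split
form all indices are linked, except the long root of $C_r$, $r\ge1$.
The only other non-Hermitian algebras with split indices are the
$\mf{so}(p,q)$ with $p-2\ge q\ge3$, and the three forms of $E_6,E_7,E_8$
with restricted root system $F_4$. There the split indices are the long
simple roots, each of which has a long neighbor. In (C2), split indices
$i<r$ occur only for $\mf{sp}(2r,\R)$.

\section{The tiling of a compact group}

In this section $G$ is compact and simply connected. We begin with a
well-known inequality.

\begin{lemma}\label{lem:lip}
For all $g,h\in G$ one has $\|q(g)-q(h)\|\le d(g,h)$.
\end{lemma}
\begin{proof}
Put $x=q(g)$ and $y=q(h)$. After conjugation, a shortest geodesic between
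the two conjugacy classes has the form $\exp(x)\exp(t\eta)$,
$0\le t\le1$. It is orthogonal to the class of $\exp x$, which means that
$\Ad_{\exp x}\eta=\eta$. Conjugating by the centralizer of $\exp x$, we
may take $\eta\in\mf{t}$. Then $x+\eta=wy$ for some $w\in\Waff$. As
$x,y$ lie in the same closed alcove, $\|\eta\|=\|wy-x\|\ge\|y-x\|$.
\end{proof}

For $g\in G$ let
\[ F_g=\{x\in\ol{A}\ |\ g=[\exp x,k]\text{ for some }k\in G\}.\]

\begin{proposition}\label{prop:fixed}
The set $F_g$ is nonempty and convex. There is a single $k\in G$ such
that $g=[\exp x,k]$ and $\Ad_k(x-y)=x-y$ for all $x,y\in F_g$.
\end{proposition}
\begin{proof}
The equation $g=[\exp x,k]$ is equivalent to
$g^{-1}\exp x=k\exp(x)k^{-1}$. Hence $F_g$ is the fixed point set of
\[ \phi\colon\ol{A}\to\ol{A},\qquad x\mapsto q(g^{-1}\exp x).\]
By Lemma \ref{lem:lip}, $\phi$ does not increase distances. It has a
fixed point by Brouwer's theorem. If $x,y$ are fixed and $v$ lies on the
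segment between them, the inequalities $\|\phi(v)-x\|\le\|v-x\|$ and
$\|\phi(v)-y\|\le\|v-y\|$ force $\phi(v)=v$. So $F_g$ is convex.

Pick $v$ in the relative interior of $F_g$, and $k$ with $g=[\exp v,k]$.
Suppose $v\pm\eta\in F_g$, and consider the broken geodesic
\[ \gamma(t)=\begin{cases}\exp(v)\exp(t\eta),&-1\le t\le0,\\
\exp(v)\exp(t\Ad_k^{-1}\eta),&\phantom{-}0\le t\le1.\end{cases}\]
Since $\gamma(1)=k^{-1}g^{-1}\exp(v+\eta)k$, we have
$q(\gamma(\pm1))=v\pm\eta$. By Lemma \ref{lem:lip}, the end points are
at distance at least $2\|\eta\|$, which is the length of $\gamma$.
Thus $\gamma$ is minimizing and has no corner, that is,
$\Ad_k\eta=\eta$. Every difference $x-v$ with $x\in F_g$ is a multiple
of such an $\eta$. Hence $k$ commutes with $\exp(x-v)$, and
$[\exp x,k]=[\exp v,k]=g$.
\end{proof}

Consider the Lipschitz map
\[ \Phi\colon G\to G,\qquad h\mapsto\exp(q(h))\,h^{-1}.\]
It takes $k\exp(x)k^{-1}$ to $[\exp x,k]$, for $x\in\ol{A}$. The
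preimages of $g$ are the elements $g^{-1}\exp x$ with $x\in F_g$.

\begin{proof}[Proof of Theorem \ref{th:tiling}]
Let $g\in G$, and let $k$ be as in Proposition \ref{prop:fixed}. Then
$g\in\ol{V}_k$. If $g=[\exp x,k']$ with $x\in A$, then also
$g=[\exp x,k]$, so $k^{-1}k'$ centralizes $\exp x$ and $k'T=kT$. Hence
the tiles are disjoint. The complement of their union lies in the image
under $\Phi$ of the null set $G\setminus q^{-1}(A)$, so it is a null
set. Finally, for $x,y\in F_g$ the vector $x-y$ is fixed by $\Ad_k$ and
by $\Ad_{\exp x}$, and therefore by $\Ad_g$.
\end{proof}

Passing to quotients, we recover Got\^o's theorem for all compact
connected semisimple groups. It will be applied below to $M'$ and $K'$.
The tiling also gives a quantitative version.

\begin{proposition}\label{prop:density}
Let $a,b\in\SU(n)$ be independent, each distributed according to the
Haar probability measure $\mu$. For every Borel set $E$,
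\[ \on{Prob}([a,b]\in E)\ge\tfrac1n\,\mu(E).\]
The constant $1/n$ cannot be improved.
\end{proposition}
\begin{proof}
Both measures are invariant under conjugation, so we may assume that $E$
is invariant. For fixed $a$ and random $b$, the conjugacy classes of
$[a,b]$ and $\Phi(bab^{-1})$ have the same distribution. Hence the left
hand side is $\mu(\Phi^{-1}(E))$. The elements $g$ fixing a nonzero
vector of $\mf{t}$ lie in finitely many proper closed subgroups. So
almost every $g$ has exactly one preimage, and
\begin{equation}\label{eq:area}
\mu(E)=\int_{\Phi^{-1}(E)}J\,d\mu,
\end{equation}
where $J$ is the absolute value of the Jacobian of $\Phi$.

Let $h=k\exp(x)k^{-1}$ with $x\in A$. The derivative of
$q(h\exp t\zeta)$ at $t=0$ is $P\zeta$, where
$P=\on{pr}_{\mf{t}}\circ\Ad_k^{-1}$. To first order,
$\Phi(h\exp t\zeta)=\exp(x)\exp(t(P\zeta-\zeta))h^{-1}$, and so
$J(h)=|\det(\id-P|_{\mf{t}})|$. Now $P|_{\mf{t}}$ is the restriction of
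the doubly stochastic matrix $Q=(|k_{ji}|^2)$ to the vectors with sum
zero. Thus $\det(\id-P|_{\mf{t}})$ is the sum of the $n$ principal minors
$\det(\id-Q')$ of size $n-1$. Each of them lies in $[0,1]$, because
\[ \det(\id-tQ')=\exp\Big(-\sum_{m\ge1}\frac{t^m}{m}\on{tr}(Q'^m)\Big),
\qquad 0\le t<1.\]
Hence $J\le n$, and the inequality follows from \eqref{eq:area}.

If $[\exp x,k]$ is the scalar $e^{2\pi i/n}$, then $\exp x$ has distinct
eigenvalues and $k$ permutes the coordinate axes cyclically, so that
$J=n$. By compactness, $J$ is uniformly close to $n$ on the preimage of
a small invariant neighborhood of this scalar. This proves sharpness.
\end{proof}

\begin{remark}
For $S\in\on{End}(\mf{t})$ with $\|S\|<1$, the map
$h\mapsto\exp(Sq(h))h^{-1}$ is a homeomorphism of $G$. Indeed, the
preimages of $g$ correspond to the fixed points of the strict
contraction $x\mapsto q(g^{-1}\exp Sx)$. On $T$ this gives the deformed
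tiling by the sets $(S-w)(A)$ in \cite[Theorem 1.3]{Mei}.
\end{remark}

\section{The subgroups of real rank one}

Let $G$ be simply connected, with $\g$ simple and noncompact. Suppose
first that $r=1$, and put $s=s_1$. For $u\in N\setminus\{1\}$ the
element $us$ lies in the open cell $\ol{N}LN$. We obtain a continuous
map
\[ \omega\colon N\setminus\{1\}\to L,\qquad us\in\ol{N}\omega(u)N.\]
Let $\Omega\subset L$ be its image. It is stable under multiplication by
$\exp\mf{a}$, since $\omega(aua^{-1})=a^2\omega(u)$ for
$a\in\exp\mf{a}$.

\begin{lemma}\label{lem:rankone}
Suppose $r=1$.
\begin{enumerate}
\item[(a)] If $\g$ is not of the form $\mf{su}(n,1)$, $n\ge1$, then
$\Omega M'=L$.
\item[(b)] Let $\g=\mf{su}(n,1)$. Let $c$ generate $\Pi$, and normalize
$\vartheta$ by $\vartheta(c)=2\pi$. Then the kernel of
$\vartheta\colon L\to\R$ is $M'\exp\mf{a}$. If $n=1$, then
$\Omega\,\Pi=L$. If $n\ge2$, then $\vartheta(\Omega)$ is a closed
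interval of length $\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $\mf{so}(m,1)$ with $m\ge4$, for $\mf{sp}(m,1)$ and for
$\mf{f}_{4(-20)}$, the algebra $\mf{m}$ is semisimple. The group $M$ is
connected, since $K/M$ is a simply connected sphere. So
$L=M'\exp\mf{a}=\Omega M'$. The remaining case is $G=\SL(2,\C)$. The
upper left entry of $us$ then takes all nonzero values, so $\Omega=L$.

(b) Realize $G/\Pi=\SU(n,1)$ by means of the form
$2\on{Re}(\bar x_0x_n)+\sum_{0<j<n}|x_j|^2$ on $\C^{n+1}$. The images of
$L$ and $N$ consist of the matrices of determinant one
\[ \begin{pmatrix}\zeta&0&0\\0&b&0\\0&0&\bar\zeta^{-1}\end{pmatrix},
\qquad
\begin{pmatrix}1&-v^*&-\frac12\|v\|^2+it\\0&1&v\\0&0&1\end{pmatrix},\]
with $\zeta\in\C^*$, $b\in\on{U}(n-1)$, $v\in\C^{n-1}$ and $t\in\R$.
The group $K/\Pi$ acts on the vector $e_0-e_n$ by a character with
kernel $\SU(n)$. Up to a sign, which we may ignore, $\vartheta$ is the
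lift of this character. Hence $e^{i\vartheta}=\zeta/|\zeta|$ on $L$, and
$M\cap\ker\vartheta=\SU(n-1)=M'$.

Write $se_0=\epsilon e_n$. The upper left entry of $us$ is
\[ \zeta(\omega(u))=\epsilon\,\big(-\tfrac12\|v\|^2+it\big).\]
For $n=1$, $\zeta$ identifies $L/\Pi$ with $\R^*$, and all values occur.
For $n\ge2$ the values fill a closed half-plane with the origin removed.
Since $N\setminus\{1\}$ is then connected, the claim follows.
\end{proof}

For arbitrary $r$ we apply the Lemma to the universal cover of $G_i$,
with $s$ a lift of $s_i$. Let $\Omega_i\subset L_i$ be the image of
$\Omega$. By construction,
\begin{equation}\label{eq:omega}
\ol{N}\ell\cap Ns_iN\ne\emptyset\qquad\text{for all }\ell\in\Omega_i.
\end{equation}
If $\g_i\cong\mf{su}(n,1)$, let $c_i\in G$ be the image of $c$. It lies
in $\Pi$, because the inclusion of $\g_i$ integrates to a homomorphism
$\SL(n+1,\C)\to G_\C$. The Lemma gives
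\begin{equation}\label{eq:full}
\begin{aligned}
\Omega_iM'&=L_iM'&&\text{if $\g_i$ is not of the form $\mf{su}(n,1)$,
$n\ge1$},\\
\Omega_i\langle c_i\rangle&=L_i&&\text{if $i$ is split}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:linked}
If $i$ is linked, then $c_i^2=1$, and every element of $c_iM'$ is a
commutator of two elements of $M$.
\end{lemma}
\begin{proof}
For each split $j$ choose an $\mf{sl}_2$-triple $e_j,h_j,f_j$ with
$e_j\in\g^{\alpha_j}$, $f_j\in\g^{-\alpha_j}$ and $e_j-f_j\in\mf{k}$.
Put $\gamma_j=\exp\pi(e_j-f_j)\in M$. Then $\gamma_j^2=c_j^{\pm1}$, and
$\gamma_j$ acts on $\g^\alpha$ by
$(-1)^{\langle\alpha,\alpha_j^\vee\rangle}$. The semisimple group $M'$
acts trivially on the lines $\g^{\pm\alpha_j}$, so it commutes with
$\gamma_j$.

If $\langle\alpha_i,\alpha_j^\vee\rangle$ is odd, then
$\gamma_j\gamma_i\gamma_j^{-1}=\gamma_i^{-1}$. As $c_i$ is central, this
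gives $c_i=c_i^{-1}=[\gamma_i,\gamma_j]$. Any $m\in M'$ is a commutator
$[m_1,m_2]$ in $M'$, and then $c_im=[\gamma_im_1,\gamma_jm_2]$.
\end{proof}

\begin{lemma}\label{lem:gen}
One has $\mf{l}=\mf{l}_1+\cdots+\mf{l}_r$ and $L=L_1\cdots L_r$.
\end{lemma}
\begin{proof}
If $X\in\mf{l}$ is $B$-orthogonal to
$[\g^{\alpha_i},\g^{-\alpha_i}]\subset\mf{l}_i$, then $X$ centralizes
$\g^{\pm\alpha_i}$. If this holds for all $i$, then $X=0$. Since $B$ is
nondegenerate on $\mf{l}$, the first claim follows. Thus
$L^\flat=L_1\cdots L_r$ is an open normal subgroup of $L$.

Consider the locally constant surjection
\[ f\colon\ol{N}LN\to L/L^\flat,\qquad \bar u\ell u\mapsto\ell L^\flat.\]
The set $O_i=\ol{N}LN\cup\ol{N}s_iLN$ is open in $G$. It is the product,
as a manifold, of the Levi subgroup $G_iL$ and the unipotent radicals of
the two corresponding parabolic subgroups. The subgroup $G_iL^\flat$ is
open and normal in $G_iL$, with quotient $L/L^\flat$. Hence $f$ extends
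to a locally constant map on each $O_i$. Distinct $O_i$ meet in
$\ol{N}LN$, so $f$ extends to $\bigcup_iO_i$. The complement of this
union consists of the cells $\ol{N}wLN$ with $w$ of length at least $2$,
and these have codimension at least $2$. So $\bigcup_iO_i$ is connected,
$f$ is constant, and $L=L^\flat$.
\end{proof}

\section{Gauss decomposition of a conjugacy class}

We keep the assumptions of the previous section. The passage from $M$ to
$G$ rests on the following observation. Fix $a=\exp y$, with $y$ in the
open positive chamber of $\mf{a}$.

\begin{lemma}\label{lem:lox}
Let $m_1,m_2\in M$. Every element of $\ol{N}m_1m_2^{-1}N$ has the form
$g_1g_2^{-1}$, with $g_j$ conjugate to $m_ja$. In particular, if $m$ is
a commutator in $M$, then $\ol{N}mN$ consists of commutators.
\end{lemma}
\begin{proof}
For $\ell\in Ma$, the map $\Ad_\ell$ has no eigenvalue of modulus one on
$\mf{n}$. By induction along the central series,
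$u\mapsto u\ell u^{-1}\ell^{-1}$ maps $N$ onto $N$. So all elements of
$N\ell$ are conjugate to $\ell$, and the same holds for $\ol{N}\ell$.
Now write
$\bar u\,m_1m_2^{-1}u=(\bar u\,m_1a)(u^{-1}m_2a)^{-1}$. For the last
claim, note that the commutators in a group are the elements
$g_1g_2^{-1}$ with $g_1$ conjugate to $g_2$.
\end{proof}

\begin{proposition}\label{prop:gauss}
Let $g\in G\setminus Z$. There are $\ell_0\in L$ and a sequence
$i_1,\ldots,i_k$ containing each of $1,\ldots,r$, such that the
conjugacy class of $g$ meets $\ol{N}\ell N$ for every
$\ell\in\Omega_{i_1}\cdots\Omega_{i_k}\ell_0$.
\end{proposition}
\begin{proof}
Let $P_j\supset LN$ be the maximal parabolic subgroup not containing
$s_j$. The intersection of its conjugates is a proper closed normal
subgroup of $G$, hence central. So $\{h\,|\,hgh^{-1}\in P_j\}$ is a
proper analytic subset of $G$. Finitely many such sets cannot cover $G$,
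and we may assume that $g$ lies in none of the $P_j$.

By the Bruhat decomposition, $g\in NwN\ell_0$, where $\ell_0\in L$ and
$w=s_{i_1}\cdots s_{i_k}$ comes from a reduced word. Every index $j$
occurs in this word, since $g\notin P_j$. Conjugating by $N$, we may
assume $g=wu\ell_0$ with $u\in N$. As the word is reduced,
\[ (Ns_{i_1}N)\cdots(Ns_{i_k}N)=NwN.\]
Let $\ell_j\in\Omega_{i_j}$. Since $L$ normalizes $\ol{N}$, it follows
from \eqref{eq:omega} that $\ol{N}\ell_1\cdots\ell_k$ contains an
element $u_1wu_2$ with $u_1,u_2\in N$. Then
\[ u_1gu_1^{-1}=(u_1wu_2)\,u_2^{-1}u\,\ell_0\,u_1^{-1}
\in\ol{N}\ell_1\cdots\ell_k\ell_0N.\qedhere\]
\end{proof}

\begin{proposition}\label{prop:land}
Let $g\in G\setminus Z$.
\begin{enumerate}
\item[(a)] If $\g$ is not Hermitian, then $g$ is conjugate into
$\ol{N}M'N$, or into $\ol{N}c_iM'N$ for a linked index $i$.
\item[(b)] If $\g$ is Hermitian, there is $z\in Z$ such that every
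element of $gzZ_0$ is conjugate into $\ol{N}M'N$.
\end{enumerate}
\end{proposition}
\begin{proof}
With the notation of Proposition \ref{prop:gauss}, put
\[ R=\Omega_{i_1}\cdots\Omega_{i_k}\ell_0M'
=(\Omega_{i_1}M')\cdots(\Omega_{i_k}M')\,\ell_0.\]
For each $\ell\in R$, the element $g$ is conjugate into
$\ol{N}\ell M'N$. If one factor $\Omega_iM'$ is stable under
multiplication by a normal subgroup of $L$, then so is $R$.

(a) Let $\Pi'\subset\Pi$ be generated by the $c_i$ with $i$ split. By
(C1) and \eqref{eq:full}, the set $R\,\Pi'$ is stable under every $L_i$.
By Lemma \ref{lem:gen} it equals $L$, so $R$ meets $\Pi'$. Again by
(C1), each element of $\Pi'$ is either $1$ or some $c_i$ with $i$
linked.

(b) Let $i<r$. If $i$ is split, then $c_i=1$ by (C2) and Lemma
\ref{lem:linked}. So in all cases $\Omega_iM'=L_iM'$. Moreover $G_i$ has
finite center, so that $M\cap G_i$ is compact and $\vartheta(L_i)=0$.

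By Lemma \ref{lem:gen}, $\vartheta$ cannot vanish on $L_r$ as well. We
may therefore rescale it so that its pull-back to the universal cover of
$G_r$ is the homomorphism of Lemma \ref{lem:rankone}(b). Then
$\vartheta(c_r)=2\pi$, and the kernel of $\vartheta\colon L\to\R$ is
\[ M'L_1\cdots L_{r-1}\exp\mf{a}_r.\]
Hence $R$ is stable under this kernel, which contains $Z_0$. It suffices
to show that $\vartheta(R)$ meets $\vartheta(Z)$. For then $R$ contains
a coset $z^{-1}Z_0$ with $z\in Z$, and this $z$ has the required
property.

The set $\vartheta(R)$ contains a translate of $\vartheta(\Omega_r)$ by
an element of $\vartheta(L)$. Write $\g_r\cong\mf{su}(n,1)$. If $n=1$,
then $\vartheta(\Omega_r)+2\pi\Z=\vartheta(L)$, so $\vartheta(R)$ meets
$2\pi\Z\subset\vartheta(Z)$.

If $n\ge2$, then $\vartheta(R)$ contains a closed interval of length
$\pi$. Such an interval meets every subgroup of $\R$ that strictly
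contains $2\pi\Z$. Since $2\pi\Z\subset\vartheta(\Pi)\subset\vartheta(Z)$,
it remains to see that $\vartheta(\Pi)\ne\vartheta(Z)$, that is, that
$Z_0$ does not map onto $Z/\Pi$. Here $\g$ is one of the algebras
\eqref{eq:list}. They have compact Cartan subalgebras, so $Z/\Pi$ is the
full center of $G_\C$. For $\mf{su}(p,q)$, the scalar $e^{2\pi i/(p+q)}$
does not lie in $K'=\SU(p)\times\SU(q)$. For $\mf{so}^*(4m+2)$ the group
$Z/\Pi$ has order $4$, while the center of $K'=\SU(2m+1)$ has odd order.
For $\mf{e}_{6(-14)}$ it has order $3$, while the center of
$K'=\on{Spin}(10)$ has order $4$.
\end{proof}

From now on $G$ is an arbitrary connected semisimple Lie group.

\begin{lemma}\label{lem:central}
If a commutator $z=[g,h]$ is central, then it has finite order.
\end{lemma}
\begin{proof}
The centralizer of $\Ad_h$ in $\on{Aut}(\g)$ contains $\Ad_g$. It is a
real algebraic group, so it has finitely many components, and some
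power $\Ad_g^m$, $m\ge1$, lies in its identity component. Thus $g^m$ is
the product of a central element and of elements $\exp X$ with
$\Ad_hX=X$. It follows that $z^m=[g^m,h]=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ore}]
Write $G=\tilde G/\Gamma$ with $\tilde G$ simply connected. Let
$\tilde Z$ be the center of $\tilde G$, let $\tilde K$ be the preimage
of $K$, and let $\tilde Z_0=\tilde Z\cap[\tilde K,\tilde K]$ be the
torsion subgroup of $\tilde Z$. The center of $G$ is $\tilde Z/\Gamma$,
so (iii) says that $\tilde Z=\Gamma\tilde Z_0$.

Clearly (i) implies (ii). A central commutator in $G$ lifts to a central
commutator in $\tilde G$, which lies in $\tilde Z_0$ by Lemma
\ref{lem:central}. So (ii) implies (iii).

We claim that for each $g\in\tilde G$ there is $z\in\tilde Z$ such that
$gz\tilde Z_0$ consists of commutators. As $\tilde G$ is the product of
its simple factors, we may assume that it is simple. The compact case is
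covered by Theorem \ref{th:tiling}. If $g$ is central, take $z=g^{-1}$
and apply that theorem to $[\tilde K,\tilde K]$. In the remaining cases
the claim follows from Proposition \ref{prop:land} and Lemmas
\ref{lem:linked} and \ref{lem:lox}. Now assume (iii). Then $z\tilde Z_0$
contains some $\gamma\in\Gamma$. Since $g\gamma$ is a commutator, so is
the image of $g$ in $G$. This proves (i).

For the last assertion we use Got\^o's argument with Coxeter elements.
Let $H$ be compact, connected and semisimple, with maximal torus $T$,
and let $k\in N_H(T)$ represent a Coxeter element $w$. Since $\id-w$ is
invertible, all elements of $Tk$ are conjugate. All Coxeter elements are
conjugate as well, so the class $\mathcal{D}$ of $k$ is independent of
the choices. It is thus stable under inversion and under automorphisms
of $H$. Writing $t=(tk)k^{-1}$ for $t\in T$, we see that
$H=\mathcal{D}\mathcal{D}^{-1}=\mathcal{D}\mathcal{D}$.

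If $G$ has trivial center, it is a direct product of simple groups. So
we may assume that $G$ is simple and noncompact, and we identify
subgroups of $\tilde G$ with their images. Take $H=M'$, and choose
$a=\exp y$ in Lemma \ref{lem:lox} with $w_0y=-y$, where $w_0$ is the
longest element of the restricted Weyl group. Let $\mathcal{C}$ be the
conjugacy class containing $\mathcal{D}a$. A representative of $w_0$
normalizes $M'$, and conjugates $\mathcal{D}a$ to
$\mathcal{D}a^{-1}=(\mathcal{D}a)^{-1}$. Hence
$\mathcal{C}=\mathcal{C}^{-1}$. By Proposition \ref{prop:land}, every
element of $G$ is conjugate into $\ol{N}M'N$. By Lemma \ref{lem:lox},
this set lies in $\mathcal{C}\,\mathcal{C}^{-1}=\mathcal{C}\,\mathcal{C}$.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item Suppose $\g$ is simple and not in the list \eqref{eq:list}. Then
\eqref{eq:full} gives $R\,\Pi=L$. So in a connected linear group with
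Lie algebra $\g$, all noncentral elements are commutators. The
non-commutators are exactly the central elements outside $[K,K]$.
\item For the other groups violating (iii), we have not determined the
exact set of commutators.
\end{enumerate}
\end{remarks}

\section{Proof of Theorem \ref{th:bracket}}

We may assume that $\g$ is simple. Suppose first that it is not in the
list \eqref{eq:list}. We show by induction on $\dim\g$ that every
$X\ne0$ is a bracket. If $\g$ is compact, Kostant's convexity theorem
shows that $X$ is conjugate into $\mf{t}^\perp$, which equals $[x,\g]$
for regular $x\in\mf{t}$.

Let $\g$ be noncompact. By (C1) and (C2), no $\g_i$ is isomorphic to
$\mf{su}(n,1)$ with $n\ge2$. Take $y\in\mf{a}$ with
$\alpha_i(y)=\delta_{i,1}$, and let $\mf{h}$ be its centralizer. The
induction hypothesis applies to $\mf{h}'=[\mf{h},\mf{h}]$, whose rank
one subalgebras are $\g_2,\ldots,\g_r$. Let
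\[ \chi\colon\g=\mf{h}\oplus\mf{h}^\perp\to\mf{h}/\mf{h}'\]
be the projection. It vanishes on all restricted root spaces, on
$[\mf{m},\mf{m}]$, and on $\mf{l}_i$ for $i>1$. By Lemma \ref{lem:gen},
its restriction to $\g_1$ is surjective. This restriction factors
through the projection $p\colon\g_1\to\mf{l}_1/[\mf{m}_1,\mf{m}_1]$. The
target of $p$ is $\C$ if $\g_1\cong\mf{sl}(2,\C)$, and is
$\mf{a}_1\cong\R$ otherwise.

The orthogonal complement of $\g_1$ is the sum of a subspace of $\mf{l}$
centralizing $\g_1$ and a $G_1$-stable sum of root spaces. Hence, if
$X_1$ denotes the $\g_1$-component of $X$,
\begin{equation}\label{eq:chi}
\chi(\Ad_hX)=\chi(\Ad_hX_1)+\chi(X-X_1),\qquad h\in G_1.
\end{equation}
The orbit of $X$ spans $\g$, so we may assume $X_1\ne0$. We claim that
$\psi(h)=p(\Ad_hX_1)$ is then surjective. It is not identically zero,
and $\psi(s_1h)=-\psi(h)$, so it is not constant. As $G_1$ is generated
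by unipotent one-parameter subgroups, there are $h\in G_1$ and a
nilpotent $e\in\g_1$ such that $\psi(\exp(te)h)$ is a nonconstant
polynomial in $t$. In the complex case we may let $t$ range over $\C$,
and the claim follows. In the real case the range of $\psi$ is
unbounded, symmetric and connected, so it is all of $\R$.

By \eqref{eq:chi}, we may now assume $\chi(X)=0$. By induction,
$X=[Y,Y']+X'$ with $Y,Y'\in\mf{h}'$ and $X'\in\mf{h}^\perp$. For large
$t$, the map $\ad(Y+ty)$ is invertible on $\mf{h}^\perp$, and it takes
$Y'$ to $[Y,Y']$. So $X$ lies in its range.

Suppose next that $\g$ is in the list \eqref{eq:list}. Let
$\mf{t}\subset\mf{k}$ be a Cartan subalgebra, and regard the roots of
$\g\otimes\C$ as real linear forms on $\mf{t}$. The center of $\mf{k}$
is spanned by an element $\xi$ on which the compact roots vanish and the
noncompact roots take the values $\pm1$. We will show that $\xi$ is not
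a bracket, using two classical facts.
\begin{enumerate}
\item There is a closed convex $\Ad(G)$-invariant cone
$\mathcal{K}\subset\g$, containing no line, such that
$\mathcal{K}\cap\mf{t}$ is defined by the inequalities $\beta\ge0$, for
the roots $\beta$ with $\beta(\xi)=1$ \cite{Vin,Pan}.
\item Every Cartan subalgebra of $\g$ is conjugate to one obtained from
$\mf{t}$ by Cayley transforms in strongly orthogonal noncompact roots
$\beta_1,\ldots,\beta_m$. The latter contains
$\bigcap_j\ker\beta_j\subset\mf{t}$; see \cite{Sug} or
\cite[Ch.~VI]{Kna}.
\end{enumerate}
Given $\beta_1,\ldots,\beta_m$, let $w$ be the product of the
corresponding reflections, and put
\[ \eta=(\id+w)(\xi)\in\bigcap_j\ker\beta_j.\]
If $\beta(\xi)=1$, then $\beta(\eta)=1+(w\beta)(\xi)\ge0$, so
$\eta\in\mathcal{K}$. The element $\xi$ is a fundamental coweight. Its
node is the $q$-th node of $A_{p+q-1}$, a spin node of $D_{2m+1}$, or a
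minuscule node of $E_6$. In each case the opposition involution moves
this node. So $-\xi$ is not in the Weyl group orbit of $\xi$, and
$\eta\ne0$.

Thus every Cartan subalgebra meets $\mathcal{K}\setminus\{0\}$. Regular
semisimple elements are dense, and the unit vectors of $\mathcal{K}$,
for any norm, form a compact set. It follows that every $X\in\g$
commutes with some nonzero $\eta\in\mathcal{K}$, and then
$B([X,Y],\eta)=0$ for all $Y$. On the other hand, the average of $\eta$
over $\Ad(K)$ is a multiple of $\xi$. It is nonzero, since some linear
form is positive on $\mathcal{K}\setminus\{0\}$. Hence
$B(\xi,\eta)\ne0$, and $\xi\ne[X,Y]$. \qed

\end{document}
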